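\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
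\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Zt}{\mathbb{Z}/2}
\newcommand{\B}{\mathrm{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\lra}{\longrightarrow}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Noether's problem for $\Spin_{15}$ and $\Spin_{16}$]{Noether's problem for the groups $\Spin_{15}$ and $\Spin_{16}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quotients of generically free representations of the complex groups $\Spin_{15}$ and $\Spin_{16}$. The main result is that they are stably rational. Stable rationality was known for $\Spin_n$ with $n\le 14$, and Merkurjev had conjectured that even retract rationality fails for every $n\ge 15$. It follows that the $16$-dimensional quadratic forms with trivial discriminant and Clifford invariant can be parametrized by independent variables, and that the extraspecial groups of order $2^{15}$ have stably rational fields of invariants.
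\end{abstract}

\maketitle

\section{Introduction}

Quadratic forms of a given dimension can be written down in terms of independent parameters, namely their diagonal entries, and so can the forms with trivial discriminant. The matter becomes difficult when the Clifford invariant is also required to vanish. Such forms were described by Pfister up to dimension $12$ and by Rost in dimension $14$. They are the forms that come from torsors under the spin group, so the question belongs to Noether's problem: is the quotient $R/\Spin_n$ of a generically free representation $R$ stably rational? The answer does not depend on $R$. If it is positive, one says that the classifying stack $\B\Spin_n$ is stably rational.

Bogomolov \cite{Bo} asserted this for all $n$, but his argument does not work for the spin groups (see \cite{RS}, Section 1). Kordonski\u\i\ \cite{Ko} settled the cases $n=7$ and $n=10$. The weaker property of retract rationality was established by Colliot-Th\'el\`ene and Sansuc \cite{CS} for $n\le 12$ and by Merkurjev \cite{M2} for $n\le 14$. Reichstein and Scavia \cite{RS} then proved stable rationality for $n\le 14$, using dense orbits in the projectivized spin and half-spin representations. There are no such orbits for $n\ge 15$. At the same point, the essential dimension of $\Spin_n$ jumps from $7$ to $23$ and begins to grow exponentially \cite{BRV}. Karpenko \cite{K2} showed that the generic $16$-dimensional form in question is not Witt equivalent to a sum of three forms similar to $3$-fold Pfister forms. Merkurjev conjectured that $\B\Spin_n$ is not retract rational for any $n\ge 15$ (\cite{M1}, Conjecture 4.5; see also \cite{M2}).

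Our main result is that $\B\Spin_{15}$ and $\B\Spin_{16}$ are stably rational over $\C$ (Theorem \ref{thm:main}). This settles the first open cases of the problem and disproves the conjecture. As consequences, we obtain a rational parametrization of the $16$-dimensional forms with trivial discriminant and Clifford invariant, and stable rationality for the extraspecial groups of order $2^{15}$ (Corollary \ref{cor:main}). The cases $n\ge 17$ are not decided here.

It is well known that a spin group may be replaced, in this problem, by a finite group of Heisenberg type (\cite{Boe}, Section 1.5.4). That finite group lies in many different products of spin groups. We pass back and forth between two of them, and solve a system of linear equations each time. This leads to an algebra of degree $16$ with an involution that becomes hyperbolic over a quadratic extension. We then use the flag varieties of $E_8$, $E_7$ and $E_6$ to simplify this situation until the quotient can be computed by hand. The relation of these groups to involutions of degree $16$ and $8$ goes back to Garibaldi \cite{Ga} and to Garibaldi, Parimala and Tignol \cite{GPT}. We also rely on theorems of Becher \cite{Be} and Karpenko \cite{K1}.

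The paper is organized as follows. Section \ref{sec:prelim} collects the tools for comparing quotient stacks and recalls the reduction to a finite group. Section \ref{sec:iso} contains the linear algebra (Proposition \ref{prop:exchange}). In Section \ref{sec:exc}, we attach a stack to each of $E_6$, $E_7$, $E_8$, compare the three stacks (Proposition \ref{prop:levi}) and show that they are stably rational (Proposition \ref{prop:E6}). Section \ref{sec:main} completes the proof.

\subsection*{Notation}
We work over $\C$, and all fields contain $\C$. We write $\PP(N)$ for the space of lines in $N$, and $\SB(A)$ for the Severi--Brauer variety of a central simple algebra $A$. A \emph{twisted form} of a $G$-variety is its twist by a $G$-torsor over a field. Our reference for algebras with involution and Galois cohomology is \cite{KMRT}.

\section{Quotient stacks and Pauli groups}\label{sec:prelim}

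In this section, we recall how to compare the stable birational types of quotients. By a \emph{stack} we mean a reduced and irreducible quotient stack $\cX=[X/G]$ of finite type, with $G$ a linear algebraic group. A \emph{model} of $\cX$ is a variety which is open and dense in a vector bundle over $\cX$. For example, a generically free representation $R$ of $G$ gives a model birational to $(X\times R)/G$. By the no-name lemma \cite{BK}, any two models are stably birational. We write $\cX\approx\cY$ if $\cX$ and $\cY$ have stably birational models, and call $\cX$ \emph{stably rational} if its models are. These notions, and the next lemma, make sense over any field.

\begin{defn}
i) A morphism of stacks $\cX\to\cY$ is \emph{pure} if there is a dense open substack $\cY^0\subset\cY$ such that, for every field $F$, the fibre over every $F$-point of $\cY^0$ is stably rational over $F$.

ii) A morphism is \emph{of flag type} if it is smooth and representable with geometrically irreducible fibres, and every fibre over a field which has a rational point is rational.
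\end{defn}

Dense open immersions, vector bundles, their projectivizations and $\Gm$-torsors are pure. A projective homogeneous variety with a rational point is rational (\cite{Bor}, Theorem 21.20). So, smooth families of twisted flag varieties are of flag type.

\begin{lemma}\label{lem:pure}
{\rm i)} If $\cX\to\cY$ is pure, then $\cX\approx\cY$.

{\rm ii)} Let $\cX\to\cB$ and $\cX'\to\cB$ be of flag type. Assume that a point of $\cB$ over a field lifts to $\cX$ if and only if it lifts to $\cX'$. Then both projections of $\cX\times_{\cB}\cX'$ are pure, and so $\cX\approx\cX'$.
\end{lemma}

\begin{proof}
i) Let $Y$ be a model of $\cY$. We have $\cX\approx\cX\times_{\cY}Y$, and a model of the latter stack maps to $Y$ with stably rational generic fibre.

ii) Every fibre of either projection has a rational point, hence is rational.
\end{proof}

A \emph{frame} of a non-degenerate quadratic space $V$ is an ordered orthogonal decomposition into lines. Fix a frame, and let $\Delta(V)\subset\SO(V)$ be its stabilizer, the group of diagonal matrices. Then $\SO(V)/\Delta(V)$ is the variety of all frames. Suppose that $\SO(V)\times G$ acts on an irreducible variety $Y$, and that $Y'\subset Y$ is locally closed and stable under $\Delta(V)\times G$. We call the frame $g\Delta(V)$ \emph{adapted} to $y\in Y$ if $g^{-1}y\in Y'$.

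\begin{lemma}\label{lem:frames}
Consider the variety of pairs consisting of a point $y\in Y$ and an adapted frame. Assume that it is non-empty, and that it is obtained by choosing $y$ and then the lines of the frame in some order, subject to open conditions, each line in a subspace of $V$ of constant dimension which depends algebraically and equivariantly on the previous choices. Then
\[
[Y'/(\Delta(V)\times G)]\lra[Y/(\SO(V)\times G)]
\]
is pure. This applies in particular to $Y'=Y$.
\end{lemma}

\begin{proof}
The first stack is the quotient of the variety of pairs by $\SO(V)\times G$. So, the morphism is a composition of dense open immersions and projectivized vector bundles. If $Y'=Y$, each line is chosen in the orthogonal complement of the previous ones.
\end{proof}

\begin{defn}
Let $S_m$ be a vector space of dimension $2^m$. A \emph{Pauli group} is an elementary abelian $2$-subgroup $H_m\subset\PGL(S_m)$ which acts irreducibly.
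\end{defn}

\begin{rem}\label{rem:pauli}
We will use the following standard facts.

i) The group $H_m$ has order $4^m$ and is unique up to conjugation. Any $2m$ anticommuting involutions of $S_m$ generate a Pauli group. We take $H_1$ to be generated by $\eps_1$ and $\eps_2$, where
\[
\eps_0=\sm1001,\qquad \eps_1=\sm0110,\qquad \eps_2=\sm100{-1}.
\]
We may identify $H_{l+m}$ with $H_l\times H_m$, acting on $\PP(S_l\otimes S_m)$. The action lifts to $S_m$ up to sign, so $\cO(2)$ is linearized.

ii) The bilinear forms on $S_m=S_1^{\otimes m}$ which $H_m$ preserves up to scalars are tensor products of such forms on $S_1$. Up to scalars, the symmetric ones correspond to the quadratic forms of Arf invariant $0$ on $H_m$ that refine the commutator pairing. The normalizer of $H_m$ permutes them transitively.

iii) Twisting $\End(S_m)$ by an $H_m$-torsor gives a tensor product of $m$ quaternion algebras, which we denote by $A_m$. A form as in ii) induces an involution on $A_m$ which is a tensor product of involutions on the factors.
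\end{rem}

The following reduction is known (\cite{Boe}, Section 1.5.4; \cite{M2}, Corollary 5.7).

\begin{prop}\label{prop:finite}
We have $\B\Spin_{15}\approx\B\Spin_{16}\approx[\PP(S_7)/H_7]$.
\end{prop}

\begin{proof}
Let $S_7$ be a half-spin representation of $\Spin_{16}$. It restricts to the spin representation of $\Spin_{15}$. For $n=15,16$, the morphism
\[
[(S_7\setminus\{0\})/\Spin_n]\lra[\PP(S_7)/\SO_n]
\]
is a torsor under $\Gm/\mu_2\cong\Gm$. By Lemma \ref{lem:frames}, $\B\Spin_n\approx[\PP(S_7)/\Delta(\C^n)]$. The group $\Delta(\C^{15})$ is a Pauli group, since it is generated by the images of $14$ anticommuting elements $e_je_{15}$ of the Clifford algebra. Finally, $\Delta(\C^{16})=\Delta(\C^{15})\times\{\pm1\}$, the element $-1$ acts trivially on $\PP(S_7)$, and $\B\mu_2$ is stably rational.
\end{proof}

\section{Isotropic subspaces of a spin representation}\label{sec:iso}

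The goal of this section is to replace $\PP(S_7)$ by a subvariety of codimension $20$ without changing the stable birational type of the quotient.

Let $\OO=\Mat_2(\C)^2$ be the octonion algebra, with product and norm
\[
(u,v)(u',v')=(uu'+\overline{v'}v,\ v'u+v\overline{u'}),\qquad n(u,v)=\det u-\det v.
\]
Here, the bar denotes the adjugate matrix. Put $\langle x,y\rangle=n(x+y)-n(x)-n(y)$. On $S_4:=\OO^2$, we have the quadratic forms
\[
\gamma_0=n(x)+n(y),\qquad \gamma_9=n(x)-n(y),\qquad \gamma_o=\langle o,xy\rangle\quad(o\in\OO).
\]
Let $\gamma_1,\dots,\gamma_8$ be the forms $\gamma_o$ for an orthogonal basis of elements $o$ of norm $1$. We use $\gamma_0$ to identify quadratic forms with symmetric matrices. Then $\gamma_0=1$, and $\gamma_o$ is the operator $(x,y)\mapsto(o\bar y,\bar xo)$, whose square is $n(o)$. So, $\gamma_1,\dots,\gamma_9$ are anticommuting involutions. Their product is a scalar, and they generate a Pauli group $H_4$.

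Put $S:=S_4\otimes S_1$ and $U:=S_2^*$. We write
\[
S_7=\Hom(U,S),\qquad H:=H_7=H_4\times H_1\times H_2 .
\]
We need two larger groups which act on $\PP(S_7)$.

First, let $V'$ be the space with orthonormal basis $\gamma_1,\dots,\gamma_9$. The group $\Spin(V')$ acts on $S_4$ by its spin representation. It fixes the form $\gamma_0$, it acts on the forms in $V'$ in the standard way, and $\Delta(V')=H_4$. We put
\[
G_{V'}:=\SO(V')\times H_1\times H_2\supset H.
\]

Second, let $V$ be the span of the following eleven quadratic forms on $S$:
\[
\beta_k=\gamma_k\otimes\eps_0\quad(0\le k\le 8),\qquad \beta_9=\gamma_9\otimes\eps_1,\qquad \beta_{10}=\gamma_9\otimes\eps_2 .
\]
Then $\beta_0=1$, and $\beta_1,\dots,\beta_{10}$ are anticommuting involutions. These ten matrices and their pairwise commutators span $\mathfrak{so}_{11}$ in its spin representation. The action $\beta\mapsto -x^t\beta-\beta x$ of this Lie algebra on quadratic forms preserves $V$ and the form $-t_0^2+t_1^2+\dots+t_{10}^2$ on $V$. So, $\Spin(V)$ acts on $S$, compatibly with the inclusion $V\subset\Sym^2S^*$. The group $\Delta(V)$ is generated by the classes of $\beta_1,\dots,\beta_{10}$ in $\PGL(S)$, hence equals $H_4\times H_1$. We put
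\[
G_V:=\SO(V)\times H_2\supset H.
\]
The skew-symmetric matrix $\omega=\gamma_9\otimes\eps_1\eps_2$ anticommutes with $\beta_1,\dots,\beta_{10}$, so it is a $\Spin(V)$-invariant bilinear form. Hence,
\[
\beta*\beta':=\beta\omega^{-1}\beta'-\beta'\omega^{-1}\beta
\]
defines an equivariant map $\bigwedge^2V\to\Sym^2S^*$. Up to non-zero scalars, we have
\begin{equation}\label{eq:star}
\beta_9*\beta_{10}=\gamma_9\otimes\eps_0,\qquad \beta_9*\beta_k=\gamma_k\otimes\eps_2\quad(1\le k\le8).
\end{equation}

Let $Y_0\subset\PP(S_7)$ be the open set of injective maps $\phi\colon U\to S$. A quadratic form $\beta$ on $S$ pulls back to an element $\phi^*\beta$ of the ten-dimensional space $\Sym^2U^*$. We define
\begin{gather*}
V_\phi:=\{\,\beta\in V\mid\phi^*\beta=0\,\},\\
Y_1:=\{\,\phi\in Y_0\mid\beta_0\in V_\phi\,\},\qquad Y_2:=\{\,\phi\in Y_0\mid\beta_9,\beta_{10}\in V_\phi\,\}.
\end{gather*}
The variety $Y_1$ is a $\PGL_4$-bundle over the orthogonal Grassmannian $\OG(4,32)$. It is irreducible of dimension $117$, and it is stable under $G_{V'}$.

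To describe $Y_2$, we use the basis $f_1=(1,i)/\sqrt2$, $f_2=(1,-i)/\sqrt2$ of $S_1$. At the vector $s_1\otimes f_1+s_2\otimes f_2$, we have
\begin{equation}\label{eq:values}
\begin{gathered}
\gamma\otimes\eps_0=\gamma(s_1+s_2)-\gamma(s_1)-\gamma(s_2),\\
\gamma\otimes\eps_1=i\bigl(\gamma(s_1)-\gamma(s_2)\bigr),\qquad \gamma\otimes\eps_2=\gamma(s_1)+\gamma(s_2).
\end{gathered}
\end{equation}
So, a point $\phi=\phi_1\otimes f_1+\phi_2\otimes f_2$ of $Y_0$ lies in $Y_2$ if and only if $\phi_1$ and $\phi_2$ have $\gamma_9$-isotropic images. The linear maps $U\to S_4$ with isotropic image form an irreducible variety of dimension $54$, because it is the birational image of a vector bundle of rank $16$ over $\OG(4,16)$. Hence, $Y_2$ is irreducible of dimension $107$.

We will connect $Y_1$ and $Y_2$ through the following locus.

\begin{defn}
Let $W$ be the set of those $\phi\in Y_1$ which satisfy:

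i) The map $V'\to\Sym^2U^*$, $\gamma\mapsto\phi^*(\gamma\otimes\eps_0)$, is injective. Its image is then the kernel of a linear form $\xi$ on $\Sym^2U^*$.

ii) The linear forms $\ell_j(\gamma):=\xi\bigl(\phi^*(\gamma\otimes\eps_j)\bigr)$ on $V'$, $j=1,2$, are independent.

iii) $\ell_1(\gamma_9)=\ell_2(\gamma_9)=0$.

iv) $V_\phi$ is a non-degenerate plane in $V$.
\end{defn}

Conditions i) and iii) imply that $\xi$ vanishes on $\phi^*V$, so that $\dim V_\phi\ge2$. Given these two conditions, iv) is therefore open.

\begin{lemma}\label{lem:example}
The set $W$ is not empty.
\end{lemma}

\begin{proof}
Let $a,b,c,d$ be coordinates on $U$. We define $\phi_j=(x_j,y_j)\colon U\to\OO^2$ by
\begin{align*}
x_1&=\bigl(\sm abcd,\,0\bigr),& y_1&=\bigl(\sm000{-d},\,0\bigr),\\
x_2&=\bigl(\sm a000,\,0\bigr),& y_2&=\bigl(\sm ab{-b}0,\ \sm a{-c}{b+c}{-d}\bigr).
\end{align*}
Then $\phi$ is injective, $\langle x_1,x_2\rangle=ad$, and $\langle y_1,y_2\rangle=-ad$. By \eqref{eq:values}, $\phi^*\beta_0=0$ and $\phi^*(\gamma_9\otimes\eps_0)=2ad$. Since $x_2y_1=0$, we have $\phi^*(\gamma_o\otimes\eps_0)=\langle o,x_1y_2\rangle$, where
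\[
x_1y_2=\left(\begin{pmatrix}a^2-b^2&ab\\ac-bd&bc\end{pmatrix},\ \begin{pmatrix}a^2-c^2&ab-cd\\ab+ac-cd&b^2+bc-d^2\end{pmatrix}\right).
\]
These eight entries span the same space as $ab$, $ac$, $bc$, $bd$, $cd$ and the differences of the four squares. So, i) holds, and $\xi$ is the sum of the coefficients of $a^2,b^2,c^2,d^2$. Applying $\xi$ to each entry, we find
\[
\xi(x_1y_1)=\bigl(\sm000{-1},\,0\bigr),\qquad \xi(x_2y_2)=\bigl(\sm1000,\,\sm1000\bigr).
\]
These octonions are independent, which gives ii). Next,
\[
n(x_1)-n(y_1)=ad-bc,\qquad n(x_2)-n(y_2)=c^2-b^2-ad+bc .
\]
Both forms are killed by $\xi$, which gives iii). The first one is not in the span of the eight entries above, so $\dim V_\phi=2$. Their sum is $\phi^*\beta_{10}=c^2-b^2$, and this equals $\langle o,x_1y_2\rangle$ for $o=\bigl(\sm0001,\sm0001\bigr)$. Thus, $V_\phi$ has the orthogonal basis $\beta_0$, $\beta_{10}-\gamma_o\otimes\eps_0$. Since $n(o)=0$, these vectors have norms $-1$ and $1$. This proves iv).
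\end{proof}

\begin{prop}\label{prop:exchange}
We have $[\PP(S_7)/H]\approx[Y_2/H]$.
\end{prop}

\begin{proof}
Let $Y\subset Y_0$ be the locus where $V_\phi$ is a non-degenerate plane. It contains $W$, so it is not empty. As $\SO(V)$ acts transitively on such planes, $Y=G_V\cdot(Y\cap Y_2)$. The set $Y\cap Y_2$ is open in $Y_2$, so $Y$ is irreducible. We will show
\begin{multline*}
[Y_0/H]\approx[Y_0/G_V]\approx[Y_1/H]\approx[Y_1/G_{V'}]\\
\approx[W/H]\approx[Y/G_V]\approx[Y_2/H].
\end{multline*}
Each step is an application of Lemma \ref{lem:frames}. The first and the third are the case in which all frames are adapted.

For the second step, we claim that $V_\phi=\C\beta_0$ for general $\phi\in Y_1$. Otherwise, $Y\cap Y_1$ would be open in $Y_1$, and hence dense. But the planes containing $\beta_0$ form a $\PP^9$, so
\[
\dim(Y\cap Y_1)\le 9+\dim Y_2=116<\dim Y_1 .
\]
This proves the claim. It follows that $V_\phi$ is an anisotropic line for general $\phi\in Y_0$. A frame of $V$ is adapted to such a $\phi$ if and only if it begins with this line.

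For the fourth step, note that i) and ii) define a $G_{V'}$-stable open subset of $Y_1$. Let $\phi$ be a point of it. A frame of $V'$ is adapted to $\phi$ if and only if its last line lies in the seven-dimensional space $\ker\ell_1\cap\ker\ell_2$ and the open condition iv) holds.

For the fifth step, let $\phi\in Y$. Then $\phi^*V$ is the kernel of a linear form $\xi'$ on $\Sym^2U^*$, and
\[
\Theta_\phi(\beta,\beta'):=\xi'\bigl(\phi^*(\beta*\beta')\bigr)
\]
is an alternating form on $V$. Up to a scalar, it depends $G_V$-equivariantly on $\phi$. Let $W'\subset Y$ be defined by
\[
\beta_0\in V_\phi,\qquad \Theta_\phi(\beta_9,\,\cdot\,)\ne0\ \text{ on }\{\beta_0,\beta_9\}^\perp,\qquad \Theta_\phi(\beta_9,\beta_{10})=0 .
\]
If $\phi\in W$, we may take $\xi'=\xi$, and \eqref{eq:star} shows that $\phi\in W'$. Conversely, let $\phi\in W'$ satisfy i). By \eqref{eq:star}, $\xi'$ kills $\phi^*(\gamma\otimes\eps_0)$ for all $\gamma\in V'$. So, we may again take $\xi'=\xi$, and iii) holds. Hence, $W$ is the open subset of $W'$ given by i) and ii). A frame $(v_0,\dots,v_{10})$ which is adapted with respect to $W'$ is obtained as follows. Choose $v_0$ in $V_\phi$, then $v_9$ in $v_0^\perp$, then $v_{10}$ in the kernel of the non-zero linear form $\Theta_\phi(v_9,\,\cdot\,)$ on $\{v_0,v_9\}^\perp$, and then the other lines. Lemma \ref{lem:frames} shows that $[W'/H]$ is irreducible and pure over $[Y/G_V]$.

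In the last step, a frame is adapted to $\phi\in Y$, with respect to $Y\cap Y_2$, if and only if its last two lines lie in $V_\phi$.
\end{proof}

\section{Pairs of subspaces and the groups $E_6$, $E_7$, $E_8$}\label{sec:exc}

In this section, we introduce three stacks and determine their stable birational types. For $r=6,7,8$, let $G=G_r$ be the simply connected group of type $E_r$, with maximal torus $T$ and Borel subgroup $B\supset T$. Let $\theta$ be the Chevalley involution. It inverts $T$ and sends the root vector $e_\rho$ to $-e_{-\rho}$. Put $K:=G^\theta$, and let $\fg=\fk\oplus\fp$ be the eigenspace decomposition. The group $M:=K\cap B$ is the $2$-torsion subgroup of $T$, and $K/M$ is open in $G/B$. We add the index $r$ to any of these symbols when necessary.

The group $K$ is classical (\cite{He}, Chapter X). The table lists its natural projective representation $N$ and its closed orbit $\Omega$ in $\PP(\fp)$.
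\[
\begin{array}{c|c|c|c|c}
r&K&N&\fp&\Omega\\ \hline
6&\Sp_8/\mu_2&\C^8&\bigwedge^4_0N&\LG(4,8)\\
7&\SL_8/\mu_2&\C^8&\bigwedge^4N&\Gr(4,8)\\
8&\HSpin_{16}&\C^{16}&\text{half-spin}&\OG^+(8,16)
\end{array}
\]
Here, $\OG^+(8,16)$ is one of the two families of maximal isotropic subspaces.

\begin{defn}
We put $\cY_r:=[\Omega^2/(M\times\Zt)]$, where $\Zt$ exchanges the two factors. An $F$-point of $\cY_r$ determines a quadratic \'etale algebra $F'/F$ and a twisted form $\cA_r$ of $\End(N)$.
\end{defn}

For a root $\rho$, let $\Sigma_\rho\cong\SL_2$ be the corresponding subgroup of $G$, and put $h_\rho:=i(e_\rho-e_{-\rho})\in\fk$. Let $\alpha$ be the simple root at the branch node of the Dynkin diagram. We put
\[
\Sigma:=\Sigma_\alpha,\qquad z:=\alpha^\vee(-1),\qquad J:=N_G(\Sigma),\qquad \Gamma:=J\cap K.
\]
The centralizer of $z$ is connected, with root system $\{\pm\alpha\}\cup\alpha^\perp$. It therefore equals $J$. The group $\Gamma$ is the stabilizer of $\{\pm h_\alpha\}$ in $K$, since $\C h_\alpha=\fk\cap\Lie\Sigma$ and $\Lie\Sigma$ is generated by the $(\pm2)$-eigenspaces of $h_\alpha$.

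The first part of the next lemma is known (compare \cite{ABPTV}).

\begin{lemma}\label{lem:K}
{\rm i)} The image of $M$ in $\PGL(N)$ is a Pauli group. Thus, $M_6\cong H_3$, $M_7\cong H_3\times\mu_2$ and $M_8\cong H_4$.

{\rm ii)} The stack $[M\backslash K/\Gamma]$ is open and dense both in $\cY_r$ and in $[\Gamma\backslash G/B]$. On it, $F'$ and $\cA_r$ come from the actions of $\Gamma$ on $\{\pm h_\alpha\}$ and on $\PP(N)$.
\end{lemma}

\begin{proof}
The element $h_\rho$ is conjugate under $\Sigma_\rho$ to the coroot of $\rho$. So, its eigenvalues on $\fg$ are $0,\pm1,\pm2$, and its $(\pm2)$-eigenspaces are two lines in $\fp$. Hence, $h_\rho$ is a minuscule coweight of $\fk$ whose highest and lowest eigenspaces in $\fp$ are lines. Inspecting the minuscule coweights of $C_4$, $A_7$ and $D_8$, we see that $h_\rho$ has eigenvalues $\pm\frac12$ on $N$, and that both eigenspaces belong to $\Omega$.

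It follows that $\rho^\vee(-1)=\exp(\pi ih_\rho)$ acts on $N$ as a multiple of $h_\rho$. The $h_\rho$ span $\fk$, so $M$ acts irreducibly. This proves i). The group $K$ is transitive on the ordered pairs of complementary subspaces in $\Omega$. So, $K/\Gamma$ is the variety of unordered pairs of this kind, and ii) follows.
\end{proof}

For $r=7,8$, let $L\supset T$ be the standard Levi subgroup with derived group $G_6$, and let $Z$ be its connected centre. Choose a cocharacter $\mu$ of $Z$ with centralizer $L$. Let $P\supset L$ be the parabolic subgroup on whose Lie algebra $\mu$ has non-negative weights. Since $\mu$ takes values in $J$, the group $J\cap P$ is parabolic in $J$. The proof of the following lemma uses the usual construction of the open orbit of a symmetric subgroup \cite{Vu}.

\begin{lemma}\label{lem:open}
There is a $J$-equivariant rational map $G/B\dashrightarrow J/(J\cap P)$.
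\end{lemma}

\begin{proof}
It suffices to find a Borel subgroup $B'$ with $\Lie J+\Lie B'=\fg$ and $J\cap B'\subset P$.

Let $L_0\subset L$ be the standard Levi subgroup whose derived group $D$ has type $D_4$. Then $\Sigma\subset D$, and the image of $z$ in $\SO_8$ has the eigenvalues $1$ and $-1$ four times each. So, $z$ inverts a maximal torus $T_D$ of $D$. The product $T'$ of $T_D$ and the connected centre of $L_0$ is a maximal torus of $G$ which contains the image of $\mu$. Let $\nu$ be a general cocharacter of $T_D$. We choose $B'\supset T'$ by ordering the roots of $T'$ lexicographically, first by $\nu$ and then by $\mu$.

The element $z$ exchanges the sums of the positive and of the negative weight spaces of $\nu$ in $\fg$. So, both sums lie in $\Lie J+\Lie B'$. A root on which $\nu$ vanishes is trivial on $T_D$, hence orthogonal to all roots of $D$. As $G$ is simply laced, its root space is centralized by $D$ and thus lies in $\Lie J$. This proves $\Lie J+\Lie B'=\fg$. Finally,
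\[
J\cap B'\subset B'\cap zB'z\subset B'\cap Z_G(\nu).
\]
The last group is a Borel subgroup of $Z_G(\nu)$ whose roots are non-negative on $\mu$. Hence, it lies in $P$.
\end{proof}

\begin{prop}\label{prop:levi}
We have $\cY_7\approx\cY_6$ and $\cY_8\approx\cY_6\times\B H_1$. The second equivalence is given by a chain of pure morphisms which respects $F'$ and identifies $\cA_8$ with $\cA_6\otimes A_1$.
\end{prop}

\begin{proof}
Let $r=7$ or $8$, and put $\Gamma_L:=\Gamma\cap L$. We first show that
\begin{equation}\label{eq:levi}
[\Gamma_L\backslash G/B]\lra[\Gamma\backslash G/B]
\end{equation}
is pure. The involution $\theta$ preserves $J$ and inverts $\mu$, so it sends $J\cap P$ to the opposite parabolic subgroup of $J$. Hence, $\Gamma\cap P=\Gamma_L$ and $\Lie\Gamma+\Lie(J\cap P)=\Lie J$. This means that $\Gamma/\Gamma_L$ is open in $J/(J\cap P)$.

An $F$-point of the target of \eqref{eq:levi} is a $\Gamma$-torsor together with a rational point on the twisted form of $G/B$. That form is then rational, so its rational points are dense. By Lemma \ref{lem:open}, the twisted form of $J/(J\cap P)$ has a rational point, and is therefore rational. The fibre of \eqref{eq:levi} is a dense open subset of it. This proves purity.

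Next, twist $L$ and $G$ by an $L$-torsor. The twisted form of $L$ is the centralizer of a split torus in that of $G$. So, one of these groups is split if and only if the other is. Both are inner forms, so the twisted form of $G/B$ has a rational point if and only if that of $L/(B\cap L)=G_6/B_6$ has one. Lemma \ref{lem:pure}, ii), applied over $\B\Gamma_L$, gives
\[
[\Gamma_L\backslash G/B]\approx[\Gamma_L\backslash G_6/B_6].
\]
The kernel of the isogeny $G_6\times Z\to L$ has order dividing $3$ and is inverted by $\theta$. Hence, $L^\theta=K_6\times Z[2]$. In particular, $M=M_6\times Z[2]$ and $\Gamma_L=\Gamma_6\times Z[2]$. With Lemma \ref{lem:K}, ii), we obtain $\cY_r\approx\cY_6\times\B Z[2]$. For $r=7$, we have $Z[2]=\mu_2$, and the first claim follows.

Let $r=8$. All the stacks above lie over $\B(K\times\Zt)$, so it remains to restrict $N_8$ to $K_6\times Z[2]$. As a representation of $\Sp_8$, it has dimension $16$, and $h_\alpha$ acts on it invertibly. Hence, it is $N_6\otimes\C^2$. The group $Z[2]$ has order $4$ and commutes with $K_6$, so it acts projectively on the factor $\C^2$. This action is irreducible by Lemma \ref{lem:K}, i). Thus, $Z[2]$ acts as $H_1$.
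\end{proof}

For the rest of the paper, $G$, $B$, $J$ and $\Gamma$ refer to $r=6$. Then
\[
J=(\SL_6\times\SL_2)/\langle(-1,-1)\rangle,
\]
the subgroup $\Sigma$ is the second factor, and $z$ is the element $-1$ of either factor. We enlarge $J$ and $\Gamma$ to
\[
J':=(J\times\Gm)/\langle(z,-1)\rangle,\qquad \Gamma':=(\Gamma\times\Gm)/\langle(z,-1)\rangle .
\]

\begin{prop}\label{prop:E6}
{\rm i)} The morphism $[\Gamma\backslash G/B]\to\B\Gamma'$ is pure.

{\rm ii)} The stack $\B\Gamma'$ is stably rational. Hence, so are $\cY_6$, $\cY_7$ and $\cY_8$.
\end{prop}

\begin{proof}
i) We have $\Gamma'/\Gamma=J'/J=\Gm$. So, the morphism is a base change of $[J\backslash G/B]\to\B J'$, and it suffices to show that all fibres of the latter are stably rational.

By Hilbert's Theorem 90, every $J'$-torsor over a field $F$ is induced by a $J$-torsor $\zeta$. For $t\in F^*$, let $\zeta_t$ be the twist of $\zeta$ by the class $(t)\in H^1(F,\langle z\rangle)$. The $\zeta_t$ are the reductions to $J$ of the given $J'$-torsor. Our fibre is thus a family $X\to\Gm$ whose member over $t$ is the twist of $G/B$ by $\zeta_t$. This member has a rational point if and only if $\zeta_t$ induces the trivial $G$-torsor.

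Let $Q$ be the quaternion algebra obtained from $\zeta$ via $J\to\PGL_2$, and let $n_Q$ be its norm form. The split group $G_F$ contains
\[
\Spin_8=\Spin(n_Q\perp-n_Q)\supset\Spin(n_Q)=\SL_1(Q)\times\SL_1(Q),
\]
and a factor $\SL_1(Q)$ is conjugate to $\Sigma$ over the algebraic closure. This factor is an $F$-point of $G/J$. It gives a $J$-torsor $\zeta'$ which induces the trivial $G$-torsor and has the same quaternion algebra $Q$. Therefore, $\zeta$ differs from $\zeta'$ by a class with values in the twisted form $\SL_3(Q)$ of $\SL_6$. The map
\[
H^1(F,\langle z\rangle)\lra H^1\bigl(F,\SL_3(Q)\bigr)=F^*/\Nrd(Q^*)
\]
sends $(t)$ to $t^3$. It is surjective, because squares are reduced norms. So, $\zeta$ is one of the $\zeta'_t$, and we may assume $\zeta=\zeta'$.

Now let $t$ be a non-zero element of an extension field $E$ of $F$. The $G$-torsor induced by $\zeta_t$ is the image of the class of $t$ in $H^1(E,\SL_1(Q))=E^*/\Nrd(Q_E^*)$. It is trivial if $t$ is a reduced norm. Conversely, $\Sigma$ has Dynkin index $1$ in $G$, so the Rost invariant of this torsor is $(t)\cup[Q]$. This class vanishes only if $t$ is a reduced norm (see \cite{KMRT}, \S31.B, and \cite{GMS}). Thus, Lemma \ref{lem:pure}, ii), applies over $F$ to $X\to\Gm$ and to the family of affine quadrics $\Nrd\colon\GL_1(Q)\to\Gm$. As $\GL_1(Q)$ is rational, $X$ is stably rational.

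ii) In suitable coordinates, $\theta$ is the transposed inverse on both factors of $J$. So, $\Gamma$ consists of the classes of the pairs $(g,h)\in\SL_6\times\SL_2$ for which $g^tg$ and $h^th$ are both $1$ or both $-1$. Let $\widetilde\Gamma\subset\GL_6\times\GL_2$ be the group of pairs with
\[
g^tg=m\in\C^*,\qquad h^th=m'\in\C^*,\qquad \det(g)/m^3=\det(h)/m' .
\]
The last quantity is a sign. Multiplying $(g,h)$ by a scalar, we can make $m$ equal to this sign, and the scalar is unique up to $\pm1$. Then $\det g=1$. It follows that $\Gamma'\cong\widetilde\Gamma/\Gm$, where the central torus added to $\Gamma$ acts by scaling $h$.

The group $\Gamma'$ acts linearly on $\Hom(\C^2\otimes\C^3,\C^6)$. The open set of isomorphisms is the quotient of $\GL_6\times\GL_2$ by the diagonally embedded $\GL_2$. Hence,
\[
\B\Gamma'\approx[X_0/\PGL_2],\qquad X_0:=\widetilde\Gamma\backslash(\GL_6\times\GL_2).
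\]
Let $X_1$ be the variety of triples $(b,q_0,y)$, where $b$ and $q_0$ are symmetric matrices of sizes $6$ and $2$ and $y^2=\det b\,\det q_0\ne0$. The map $(g,h)\mapsto(g^tg,h^th,\det g\det h)$ identifies $X_0$ with the quotient of $X_1$ by the free action $(mb,m'q_0,m^3m'y)$ of $\Gm^2$. The action of $\PGL_2$ lifts to $X_1$: an element $k$ acts by $x\mapsto k^txk/\det k$ on $q_0$ and on each $(2\times2)$-block of $b$, and it fixes $y$. So, $\B\Gamma'\approx[X_1/\PGL_2]$.

A general $b$ can be written uniquely as $u^t\diag(q_1,q_2,q_3)\,u$, with $u$ block upper unitriangular. The group $\PGL_2$ acts linearly on the three blocks of $u$ above the diagonal, so we may drop them. It acts on symmetric $(2\times2)$-matrices as the special orthogonal group of the form $\det$. We are left with the generically free action of $\SO_3$ on
\[
\Bigl\{\,(q_0,q_1,q_2,q_3,y)\in(\C^3)^4\times\C^*\ \Big|\ y^2=\prod_{j=0}^3(q_j\cdot q_j)\,\Bigr\}.
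\]
Write $q_0=c_1q_1+c_2q_2+c_3q_3$, $g_{jk}=q_j\cdot q_k$ for $1\le j,k\le3$, and $\delta=\det(q_1,q_2,q_3)$. The field of invariants is generated by the $c_j$, the $g_{jk}$, $\delta$ and $y$, subject to
\[
\delta^2=\det(g_{jk}),\qquad y^2=g_{11}g_{22}g_{33}\sum_{j,k}c_jc_kg_{jk}.
\]
Substitute $g_{jk}=g_{11}g'_{jk}$, $\delta=g_{11}\delta'$ and $y=g_{11}^2y'$. The relations become
\[
\delta'^2=g_{11}\det(g'_{jk}),\qquad y'^2=g'_{22}g'_{33}\sum_{j,k}c_jc_kg'_{jk}.
\]
The second one is linear in $g'_{12}$ and does not involve $g_{11}$, and the first one is linear in $g_{11}$. So, the field is rational. The last claim follows from i), Lemma \ref{lem:K} and Proposition \ref{prop:levi}.
\end{proof}

\section{The stack $\B\Spin_{16}$ and its stable birational type}\label{sec:main}

We now combine the two previous sections. Let $\cX$ be a stack with an \'etale double cover and an Azumaya algebra $A$ on that cover. Each $F$-point of $\cX$ then gives a quadratic \'etale algebra $F'$ and an algebra $A$ over $F'$. We write
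\[
\cX\langle A\rangle\lra\cX
\]
for the Weil restriction of the Severi--Brauer scheme of $A$. Algebras given on $\cX$ itself are first pulled back to the cover. The fibres are the varieties $R_{F'/F}\SB(A)$. So, the morphism is of flag type, and a point lifts if and only if $A$ is split. By Lemma \ref{lem:pure}, ii), we may replace $A$ by a Brauer equivalent algebra without changing the stable birational type. If $\cX'\to\cX$ is pure, then so is its base change $\cX'\langle A\rangle\to\cX\langle A\rangle$.

We need the following consequence of theorems of Becher and Karpenko.

\begin{thm}\label{thm:BK}
Let $(A,\sigma)$ be a tensor product of quaternion algebras with involution, with $\sigma$ orthogonal. If $\sigma$ is isotropic, then it is hyperbolic.
\end{thm}

\begin{proof}
Over the function field of $\SB(A)$, the involution is adjoint to a Pfister form \cite{Be}. Being isotropic, it is hyperbolic there. An orthogonal involution which becomes hyperbolic over this function field is hyperbolic (\cite{K1}, Theorem 1.1).
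\end{proof}

\begin{prop}\label{prop:Y2}
We have $[Y_2/H]\approx(\cY_8\times\B H_2)\langle\cA_8\otimes A_2\rangle$.
\end{prop}

\begin{proof}
Let $I\subset\PP\Hom(U,S_4)$ be the variety of injective maps with $\gamma_9$-isotropic image. We restrict to the open part of $Y_2$ where $\phi_1$ and $\phi_2$ are injective. The element $\eps_2$ of $H_1$ exchanges $\phi_1$ and $\phi_2$, and $\eps_1\eps_2$ sends $[\phi_1:\phi_2]$ to $[-\phi_1:\phi_2]$. The map $[\phi_1:\phi_2]\mapsto[\phi_1^{\otimes2}:\phi_2^{\otimes2}]$ identifies the quotient by $\eps_1\eps_2$ with an open subset of the projectivization of $\cO(-2,0)\oplus\cO(0,-2)$ over $I^2$. This vector bundle is equivariant, by Remark \ref{rem:pauli}, i). Hence,
\[
[Y_2/H]\approx[I^2/(H_4\times H_2\times\Zt)].
\]

By Lemma \ref{lem:K}, i), and Remark \ref{rem:pauli}, we may identify $(S_4,\gamma_9)$ with the quadratic space $N_8$ in such a way that $H_4=M_8$. Then $\cA_8=A_4$. We apply Lemma \ref{lem:pure}, ii), over $\B(H_4\times H_2\times\Zt)$. The fibres of our two stacks are the Weil restrictions from $F'$ to $F$ of twisted forms of $I$ and of $\OG^+(8,16)\times\PP(S_4\otimes S_2)$, respectively. So, it suffices to compare these twisted forms for an $(H_4\times H_2)$-torsor over a field.

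Neither has a rational point unless $A_4\otimes A_2$ is split, so assume that it is. The twisted form of $I$ is then open in a projectivized vector bundle over the twisted form of $\OG(4,16)$. In particular, it is rational if it has a rational point. Let $\sigma$ be the involution on $A_4$ induced by $\gamma_9$. It remains to show that $\sigma$ has an isotropic right ideal of reduced dimension $4$ if and only if the twisted form of $\OG^+(8,16)$ has a rational point.

The index of $A_4$ equals that of $A_2$, so it divides $4$. Hence, an isotropic ideal of reduced dimension $8$ contains one of reduced dimension $4$. Conversely, let $\sigma$ be isotropic. It is hyperbolic by Remark \ref{rem:pauli}, iii), and Theorem \ref{thm:BK}. So, one of the two twisted families of maximal isotropic subspaces has a rational point. If $A_4$ is split, both have. Suppose that $A_4$ is not split. The two families embed into $\SB(C_+)$ and $\SB(C_-)$, where $C_\pm$ are the components of the Clifford algebra of $\sigma$. The algebra $C_+$ is split, because the half-spin representation $\fp$ is a linear representation of $M_8$. Since $[C_+]+[C_-]=[A_4]$ (\cite{KMRT}, Theorem 9.12), $C_-$ is not split. So, the rational point lies on the twisted form of $\OG^+(8,16)$.
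\end{proof}

\begin{thm}\label{thm:main}
The stacks $\B\Spin_{15}$ and $\B\Spin_{16}$ are stably rational over $\C$. In other words, $\C(R)^{\Spin_n}$ is stably rational for $n=15,16$ and every generically free representation $R$ of $\Spin_n$.
\end{thm}

\begin{cor}\label{cor:main}
{\rm i)} There are an open subset $X$ of an affine space over $\C$ and a non-degenerate quadratic bundle of rank $16$ on $X$ with the following property. For every field $F\supset\C$, its fibres over the points of $X(F)$ are, up to isometry, exactly the $16$-dimensional forms over $F$ with trivial discriminant and Clifford invariant.

{\rm ii)} The field of invariants of any faithful complex representation of an extraspecial group of order $2^{15}$ is stably rational.
\end{cor}

\begin{proof}
i) After adding trivial summands to a generically free representation $R$, we find a dense open subset $R^0\subset R$ which is a $\Spin_{16}$-torsor over an open subset $X$ of an affine space. A twisted form of $R$ is a vector space, so the twisted form of $R^0$ has a rational point. This means that every $\Spin_{16}$-torsor over $F$ is the fibre over a point of $X(F)$. The quadratic forms associated with $\Spin_{16}$-torsors are exactly those with trivial discriminant and Clifford invariant.

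ii) Such a group $E$ acts faithfully on $S_7$, and its image in $\PGL(S_7)$ is a Pauli group. So, $\B E\approx[\PP(S_7)/H_7]$, and Proposition \ref{prop:finite} applies.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
Recall that $\Gamma\subset\Sp_8/\mu_2$ is the stabilizer of an unordered pair $\{N^+,N^-\}$ of complementary Lagrangian subspaces. Its identity component is $\GL_4/\mu_2$. It acts on the algebra $\End(N^+)\times\End(N^-)$ and preserves the involution induced by the symplectic form, which exchanges the two factors. This gives a surjection of $\Gamma$ onto the automorphism group
\[
\overline\Gamma=\PGL_4\rtimes\Zt\ \subset\ \Pi:=(\PGL_4\times\PGL_4)\rtimes\Zt
\]
of this algebra with involution. A $\Pi$-torsor is a quadratic \'etale algebra $F'$ with an Azumaya algebra $C$ of degree $4$ over $F'$. A reduction to $\overline\Gamma$ is a unitary involution on $C$. For a $\Gamma$-torsor, $C$ is Brauer equivalent to $\cA_6\otimes_FF'$.

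The kernel of $\Gamma\to\overline\Gamma$ is the torus $\exp(\C h_\alpha)\cong\Gm$. It contains $z$ and is inverted by the non-identity component of $\Gamma$. So, the surjection extends to $\Gamma'$. Using the coordinates $(st,s^{-1}t)$ on $(\Gm\times\Gm)/\mu_2$, we get an exact sequence
\begin{equation}\label{eq:ext}
1\lra\Gm^2\lra\Gamma'\lra\overline\Gamma\lra1,
\end{equation}
in which $\overline\Gamma$ acts on $\Gm^2$ through $\Zt$, by exchanging the factors.

We write $H_3=H_1\times H_2$ and $A_3=A_1\otimes A_2$. Propositions \ref{prop:finite}, \ref{prop:exchange} and \ref{prop:Y2} give the first of the following equivalences, and Propositions \ref{prop:levi} and \ref{prop:E6}, i), give the other two:
\begin{align*}
\B\Spin_{15}\approx\B\Spin_{16}&\approx(\cY_8\times\B H_2)\langle\cA_8\otimes A_2\rangle\\
&\approx(\cY_6\times\B H_3)\langle\cA_6\otimes A_3\rangle\\
&\approx(\B\Gamma'\times\B H_3)\langle C\otimes A_3\rangle .
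\end{align*}
For $\Lambda=\Gamma',\overline\Gamma,\Pi$, put $\cX_\Lambda:=(\B\Lambda\times\B H_3)\langle C\otimes A_3\rangle$. We claim that both morphisms
\[
\cX_{\Gamma'}\lra\cX_{\overline\Gamma}\lra\cX_\Pi
\]
are pure. At every $F$-point of these stacks, $C$ is Brauer equivalent to $A_3\otimes_FF'$, and $2[A_3]=0$. Hence, both $2[C]$ and the corestriction of $[C]$ vanish.

A fibre of the second morphism is the variety of unitary involutions on $C$. Since the corestriction vanishes, there is such an involution $\tau$ (\cite{KMRT}, Theorem 3.1). The fibre is then open in the projective space of $\tau$-symmetric elements of $C$.

By \eqref{eq:ext}, a fibre of the first morphism is a gerbe with band $R_{F'/F}\Gm$. By Shapiro's lemma, its class vanishes if it vanishes over $F'$. Over $F'$, the $\overline\Gamma$-torsor reduces to the $\PGL_4$-torsor of $C$, and this lifts to $\GL_4/\mu_2\subset\Gamma'$ because $2[C]=0$. So, the fibre is $\B(R_{F'/F}\Gm)$. It is stably rational, since $R_{F'/F}\Gm$ has a free open orbit in the vector space $F'$. This proves the claim.

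Finally, we have
\[
\cX_\Pi=\bigl[\PP(\C^4\otimes S_3)^2\big/(\Pi\times H_3)\bigr].
\]
The tensors of rank $4$ in $\PP(\C^4\otimes S_3)$ form a $\PGL_4$-torsor over $\Gr(4,S_3)$. So, $\cX_\Pi$ contains $[\Gr(4,S_3)^2/(H_3\times\Zt)]$ as a dense open substack. By Lemma \ref{lem:K}, i), the product of this substack with $\B\mu_2$ is $\cY_7$, and $\cY_7$ is stably rational by Proposition \ref{prop:E6}.
\end{proof}

\begin{rem}
The restriction to $n\le16$ enters twice. In Section \ref{sec:iso}, the eleven forms in $V$ just outnumber the ten dimensions of $\Sym^2U^*$. In Section \ref{sec:exc}, the remaining Pauli group $H_4$ is the $2$-torsion of a maximal torus of $E_8$. We do not know whether $\B\Spin_{17}$ is retract rational.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABPTV} J.~Adams, D.~Barbasch, A.~Paul, P.~Trapa, D.~Vogan, \emph{Unitary Shimura correspondences for split real groups}, J. Amer. Math. Soc. \textbf{20} (2007), 701--751.

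\bibitem{Be} K.~J.~Becher, \emph{A proof of the Pfister factor conjecture}, Invent. Math. \textbf{173} (2008), 1--6.

\bibitem{Bo} F.~A.~Bogomolov, \emph{The stable rationality of quotient spaces for simply connected groups}, Mat. Sb. \textbf{130} (1986), 3--17.

\bibitem{BK} F.~A.~Bogomolov, P.~I.~Katsylo, \emph{Rationality of some quotient varieties}, Mat. Sb. \textbf{126} (1985), 584--589.

\bibitem{Boe} C.~B\"ohning, \emph{The rationality problem in invariant theory}, arXiv:0904.0899.

\bibitem{Bor} A.~Borel, \emph{Linear algebraic groups}, second edition, Springer, 1991.

\bibitem{BRV} P.~Brosnan, Z.~Reichstein, A.~Vistoli, \emph{Essential dimension, spinor groups, and quadratic forms}, Ann. of Math. \textbf{171} (2010), 533--544.

\bibitem{CS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{The rationality problem for fields of invariants under linear algebraic groups (with special regards to the Brauer group)}, in: Algebraic groups and homogeneous spaces, Narosa, 2007, 113--186.

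\bibitem{Ga} S.~Garibaldi, \emph{Orthogonal involutions on algebras of degree $16$ and the Killing form of $E_8$}, Contemp. Math. \textbf{493} (2009), 131--162.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev, J.-P.~Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. \textbf{28}, Amer. Math. Soc., 2003.

\bibitem{GPT} S.~Garibaldi, R.~Parimala, J.-P.~Tignol, \emph{Discriminant of symplectic involutions}, Pure Appl. Math. Q. \textbf{5} (2009), 349--374.

\bibitem{He} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{K1} N.~A.~Karpenko, \emph{Hyperbolicity of orthogonal involutions}, Doc. Math., Extra Volume Suslin (2010), 371--392.

\bibitem{K2} N.~A.~Karpenko, \emph{Around $16$-dimensional quadratic forms in $I^3_q$}, Math. Z. \textbf{285} (2017), 433--444.

\bibitem{KMRT} M.-A.~Knus, A.~Merkurjev, M.~Rost, J.-P.~Tignol, \emph{The book of involutions}, Colloq. Publ. \textbf{44}, Amer. Math. Soc., 1998.

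\bibitem{Ko} V.~\`E.~Kordonski\u\i, \emph{Stable rationality of the group $\Spin_{10}$}, Uspekhi Mat. Nauk \textbf{55} (2000), 171--172.

\bibitem{M1} A.~S.~Merkurjev, \emph{Invariants of algebraic groups and retract rationality of classifying spaces}, in: Algebraic groups: structure and actions, Proc. Sympos. Pure Math. \textbf{94}, Amer. Math. Soc., 2017, 277--294.

\bibitem{M2} A.~S.~Merkurjev, \emph{Rationality problem for classifying spaces of spinor groups}, Proc. Steklov Inst. Math. \textbf{307} (2019), 115--124.

\bibitem{RS} Z.~Reichstein, F.~Scavia, \emph{The Noether problem for spinor groups of small rank}, J. Algebra \textbf{548} (2020), 134--152.

\bibitem{Vu} T.~Vust, \emph{Op\'eration de groupes r\'eductifs dans un type de c\^ones presque homog\`enes}, Bull. Soc. Math. France \textbf{102} (1974), 317--333.

\end{thebibliography}

\end{document}
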